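\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}
\title{Spherical codes beyond the Shannon bound\\ with polynomial-time decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed angle $0<\theta<\pi/2$ we obtain spherical codes in $\R^n$ of minimum angle $\theta$ that exceed the Chabauty--Shannon--Wyner bound by a factor proportional to $n$ and can be decoded in polynomial time from every error of angle at most $\theta/2$. Their size is within a factor $O(\log n)$ of the largest codes known to exist. The decoder is sampled in randomized polynomial time. The construction starts from a layered concatenated code whose pairwise angles behave like those of independent random points, and then moves each word inside its Voronoi cell. Without this last step the words are computable in polynomial time, and the codes still reach the bound up to a constant factor. On the Gaussian channel they attain Shannon's expurgated exponent with polynomial-time decoding, at all rates up to a fixed distance from capacity.
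\end{abstract}

\section{Introduction}

Arranging many well separated points on the unit sphere $S^{n-1}\subset\R^n$ is a classical problem of geometry, and it is also the problem of designing equal-energy signals for a noisy channel. Let $s_n(\theta)$ be the fraction of the sphere covered by a cap of angular radius $\theta$. Chabauty \cite{Chabauty}, Shannon \cite{Shannon} and Wyner \cite{Wyner} observed that there are codes with minimum angle $\theta$ and at least $1/s_n(\theta)$ points. For fixed $\theta<\pi/2$ the exponential rate $-\ln\sin\theta$ of this bound is still the best known. Jenssen, Joos and Perkins \cite{JJP} gained a factor of order $n$, and Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} a factor of order $n\log n$. These arguments produce exponentially long lists of points and give no efficient decoder.

A second line of work asks for codes that can be stored and decoded. Wrapped codes \cite{HZ}, the torus layer codes of Torezzan, Costa and Vaishampayan \cite{TCV} and codes on Hopf foliations \cite{MCS} are designed for moderate dimensions. For growing dimension, concatenated constructions are surveyed in \cite{EZ}, and deterministic polynomial-time constructions were given by Lachaud and Stern \cite{LS} and by Sol\'e and Belfiore \cite{SB}. Lattices with polynomial-time decoders come within a factor $O(\sqrt{\log n})$ of Minkowski's bound on the minimum distance \cite{DP,MP,BP}, and spherical list decoding has recently been studied for Craig's lattices \cite{DNR}. To our knowledge, every family of spherical codes with a known polynomial-time decoder for errors up to $\theta/2$ falls short of $1/s_n(\theta)$ by an exponential factor.

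In this paper we remove this exponential loss at every acute angle. We obtain codes with at least
\[
c_\theta\,n/s_n(\theta)
\]
points and a polynomial-time decoder that corrects every error of angle at most $\theta/2$ (Theorem~\ref{thm:main}). Codes whose size is a constant fraction of $1/s_n(\theta)$ also have a polynomial-time encoder (Theorem~\ref{thm:enc}). The constructions are randomized, and the running times are polynomials of large degree depending on $\theta$. As in Shannon's expurgation argument, some words are discarded, and we have no efficient test for which ones. In Theorem~\ref{thm:main} the decoder returns the label of the codeword, whose position we can compute efficiently only to within $O(n^{-1/2})$.

Several ideas come from codes in the Hamming metric. Thommesen \cite{Thommesen} showed that concatenation with independent random inner codes reaches the Gilbert--Varshamov bound. Guruswami and Indyk \cite{GI} combined this with list decoding to correct half that distance at very low rates. Guruswami and Rudra \cite{GRmulti} list decoded the multilevel codes of Blokh and Zyablov \cite{BZ} layer by layer, using folded Reed--Solomon codes \cite{GRfold}. We add three things: an inequality showing that on the sphere this strategy has room to spare at every angle, an estimate of the distance distribution that is accurate to a factor $1+o(1)$, and a way of enlarging the packing that leaves the decoder unchanged.

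Section~\ref{sec:geom} collects the geometric inequalities. Section~\ref{sec:constr} states the theorems and describes the construction. The distance distribution is estimated in Section~\ref{sec:dist}, and the gain in density is obtained in Section~\ref{sec:dens}. Section~\ref{sec:dec} gives the decoder, completes the proofs and derives two consequences for communication.

\section{Caps and Blocks on the Sphere}
\label{sec:geom}

Put $I(t)=-\frac12\ln(1-t^2)$ for $0\le t<1$ and $I(t)=0$ for $t<0$. We write $t^+=\max(t,0)$ and $t^-=\max(-t,0)$. We use the standard estimates
\begin{equation}\label{eq:cap}
\frac{\sin^{n-1}\alpha}{\pi n}\le s_n(\alpha)\le\sin^{n-1}\alpha=e^{-(n-1)I(\cos\alpha)},\qquad 0<\alpha\le\frac\pi2,
\end{equation}
and, uniformly on compact subsets of $(0,\pi/2)$ \cite{Shannon},
\begin{equation}\label{eq:cap2}
s_n(\alpha)=(1+o(1))\frac{\sin^{n-1}\alpha}{\sqrt{2\pi n}\,\cos\alpha}.
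\end{equation}

Split the coordinates into $N$ blocks and write $x=(x_1,\dots,x_N)$. Fixing the norms of the blocks foliates the sphere by products of smaller spheres. Blocks of dimension two give the flat tori of \cite{TCV}, and our blocks will have dimension of order $\log n$. By convention a zero vector makes the angle $\pi$ with every vector.

\begin{prop}\label{p:blocks}
If $\angle(x,y)\le\phi<\pi/2$ and $0<\psi\le\pi/2$, then
\[
\sum_{i:\ \angle(x_i,y_i)>\psi}\|x_i\|^2\le\frac{\sin^2\phi}{\sin^2\psi}\,\|x\|^2 .
\]
\end{prop}
\begin{IEEEproof}
There is $t\ge0$ with $\|x-ty\|\le\|x\|\sin\phi$. Each block in the sum satisfies $\|x_i-ty_i\|\ge\|x_i\|\sin\psi$.
\end{IEEEproof}

\begin{prop}\label{p:common}
If $x=(w,u)$ and $x'=(w,u')$, with $u,u'\ne0$, satisfy $\cos\angle(x,x')\ge\tau\ge0$, then
\[
\cos\angle(u,u')\ge\tau-(1-\tau)\frac{\|w\|^2}{\|u\|\,\|u'\|}.
\]
\end{prop}
\begin{IEEEproof}
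By Cauchy--Schwarz, $\|w\|^2+\langle u,u'\rangle\ge\tau\|x\|\|x'\|\ge\tau(\|w\|^2+\|u\|\|u'\|)$.
\end{IEEEproof}

Fix $0<\theta<\pi/2$, let $\rho=\cos\theta$, and let $d=2\sin(\theta/2)$ be the corresponding Euclidean distance. Fix also a decoding radius $\phi<\pi/2$ with
\begin{equation}\label{eq:phi}
d/2\le\sin\phi<d/\sqrt e .
\end{equation}
Since $e<4$, this allows $\phi=\theta/2$ and some larger angles. Put
\[
a=\sin^2\phi,\qquad \gamma=\tfrac12\ln\frac{d^2}{ea}=\tfrac12\ln\frac{2(1-\rho)}{ea}>0,
\]
and note that $a<1-\rho$. For $0\le\tau\le\rho$ define
\[
f(\zeta)=\frac12\int_0^\zeta\Big(\ln\frac{1-w}{a}\Big)^{+}dw,\qquad
h_\tau(\zeta)=(1-\zeta)\,I\Big(\frac{\tau-\zeta}{1-\zeta}\Big).
\]
In our codes, $f(\zeta)$ will be the exponent of the probability that two words share a given fraction $\zeta$ of their blocks. The function $h_\tau(\zeta)$ will be the exponent of the probability that two such words have inner product at least $\tau$. The next inequality says that sharing blocks never makes a close pair more likely.

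\begin{prop}\label{p:exp}
For $0\le\tau\le\rho$ and $0\le\zeta<1$,
\[
f(\zeta)+h_\tau(\zeta)\ge I(\tau)+\gamma\min(\zeta,\rho).
\]
In particular $f(1)\ge I(\rho)+\gamma\rho$.
\end{prop}
\begin{IEEEproof}
The function $F=f+h_\tau$ is continuous and $F(0)=I(\tau)$. For $0<\zeta<\tau$ let $t=(\tau-\zeta)/(1-\zeta)$. Then $1-\zeta=(1-\tau)/(1-t)$ and $h_\tau'(\zeta)=-I(t)-t/(1+t)$, so
\[
F'(\zeta)=\frac12\ln\frac{1-\tau}{a}+\frac12\ln(1+t)-\frac{t}{1+t}.
\]
The sum of the last two terms is decreasing on $[0,1]$ and equals $\frac12\ln(2/e)$ at $t=1$. Hence $F'\ge\gamma$. For $\zeta>\tau$ we have $F=f$. This function is nondecreasing, and $f'\ge\frac12\ln((1-\rho)/a)>\gamma$ on $(0,\rho)$. For the last claim take $\tau=\zeta=\rho$.
\end{IEEEproof}

\section{Layered Concatenated Spherical Codes}
\label{sec:constr}

Throughout, the angles are fixed and $n$ is large. We assume that $\cos\theta$ and $a$ are rational, so that the quantities depending on them can be computed. A point of the sphere is given by a nonzero rational vector in its direction. Running times are polynomial in $n$ and in the bit length of the input. Words are indexed by \emph{labels} $\mu\in\{0,\dots,M-1\}$. We prove the following two theorems.

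\begin{thm}\label{thm:main}
For every $0<\theta<\pi/2$ there are a constant $c_\theta>0$ and a randomized polynomial-time algorithm which, for large $n$, outputs a deterministic polynomial-time decoder $\mathcal D$ with the following property. With probability at least $0.99$ there are a set $G$ of labels and points $p_\mu\in S^{n-1}$, $\mu\in G$, such that
\begin{itemize}
\item[(a)] $|G|\ge c_\theta\,n/s_n(\theta)$, and $\angle(p_\mu,p_\nu)>\theta$ for distinct $\mu,\nu\in G$;
\item[(b)] $\mathcal D(y)=\mu$ whenever $\mu\in G$ and $\angle(y,p_\mu)\le\theta/2$;
\item[(c)] $p_\mu$ is within angle $2n^{-1/2}$ of a point computable from $\mu$ in polynomial time.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:enc}
Let $\phi$ satisfy \eqref{eq:phi}. Given $n$ and $M\le n/s_n(\theta)$, a randomized polynomial-time algorithm outputs a polynomial-time encoder $\mu\mapsto\hat x_\mu\in S^{n-1}$ and a deterministic polynomial-time list decoder such that
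\begin{itemize}
\item[(a)] with probability $1-o(1)$ the list decoder finds, for every $y$, all labels $\mu$ with $\angle(y,\hat x_\mu)\le\phi$;
\item[(b)] for $\mu\ne\nu$ we have $\Pr[\angle(\hat x_\mu,\hat x_\nu)\le\alpha]\le(1+o(1))s_n(\alpha)$, uniformly for $\alpha$ in any compact subset of $[\theta,\pi/2)$.
\end{itemize}
\end{thm}

Call a label \emph{isolated} if its word makes an angle greater than $\theta$ with all the other words. By (b), the expected fraction of labels that are not isolated is at most $(1+o(1))Ms_n(\theta)$. The isolated words form a code of minimum angle greater than $\theta$, and choosing the nearest word in the list decodes it up to $\theta/2$. For $M=\lfloor1/(2s_n(\theta))\rfloor$ this code has expected size at least $(1/4-o(1))/s_n(\theta)$.

The idea of the construction is as follows. Each block of a word is read from a small random table. The address in the table has several layers, and each layer is protected by its own algebraic code. The result is list decodable up to $\phi$ and has exponentially more than $1/s_n(\theta)$ words, so we keep a random part of it. A small fraction of the coordinates is left uncoded and filled with fresh random values. These coordinates will provide the directions in which the words are moved.

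\subsection{The construction}

Three constants are chosen, in this order: a small rational $\varepsilon>0$ depending on $\theta$ and $\phi$, a list size $\ell$ depending on $a$ and $\varepsilon$, and a large integer $m$ depending on all of these. The requirements on them appear in the proofs. Let $q$ be a prime with $n<q\le2n$, and put
\[
\Sigma=\F_q^m,\qquad B=\Big\lceil\frac{m\ln q}{\varepsilon}\Big\rceil,\qquad \eta=\frac{m\ln q}{B},\qquad Q=|\Sigma|=e^{\eta B},\qquad N=\Big\lfloor\frac nB\Big\rfloor .
\]
Then $\varepsilon/2\le\eta\le\varepsilon$ and $Nm<q$. Split the $n$ coordinates into $N$ blocks of dimension $B$ or $B+1$. The first $N_0=\lfloor a\varepsilon N/2\rfloor$ blocks together form the \emph{free part}, and the others are \emph{coded blocks}.

\begin{itemize}
\item[(i)] \emph{Outer codes.} Let $\omega$ generate $\F_q^*$. The folded Reed--Solomon code $\mathcal C_k\subset\Sigma^N$ \cite{GRfold} consists of the vectors $(p(1),p(\omega),\dots,p(\omega^{Nm-1}))$ with $\deg p<km$, read in groups of $m$ symbols. Put
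\[
k_j=\big\lfloor N\big(1-ae^{2(j+4)\eta}\big)\big\rfloor ,
\]
let $J$ be the largest $j$ with $k_j\ge1$, and let $\mathcal C=\mathcal C_{k_1}\times\dots\times\mathcal C_{k_J}$. The $j$th factor is called \emph{layer} $j$. An element $c\in\mathcal C$ assigns an address $c_i\in\Sigma^J$ to each block $i$. We have
\begin{equation}\label{eq:J}
e^{-(J+4)\eta}\ge\sqrt a,\qquad J\le\varepsilon^{-1}\ln(1/a).
\end{equation}

\item[(ii)] \emph{Tables.} For each coded block $i$ and each address $t\in\Sigma^J$, draw independently a standard Gaussian vector $v_i(t)$ of the dimension of the block, conditioned on $e^{-\eta/2}B\le\|v_i(t)\|^2\le e^{\eta/2}B$. There are at most $NQ^J=n^{O(1)}$ entries.

\item[(iii)] \emph{Selection.} Choose a uniformly random linear isomorphism $T:\F_q^{\dim\mathcal C}\to\mathcal C$. Identify each label with its expansion in base $q$. We check below that $M\le|\mathcal C|$.

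\item[(iv)] \emph{Free parts.} For each label $\mu$ let $W_\mu$ be a standard Gaussian vector of the dimension of the free part, conditioned on $e^{-\eta/2}N_0B\le\|W_\mu\|^2\le e^{\eta/2}N_0B$. The family $(W_\mu)$ is $(n+1)$-wise independent.
\end{itemize}
The choices in (ii), (iii) and (iv) are independent of each other. For $c=T(\mu)$, the \emph{ideal word} $x_\mu\in S^{n-1}$ is the normalization of
\begin{equation}\label{eq:word}
\big(W_\mu,\ v_{N_0+1}(c_{N_0+1}),\ \dots,\ v_N(c_N)\big).
\end{equation}

The algorithm uses finite approximations of these vectors. A polynomial-time sampler, fed with polynomially many random bits, produces a vector whose law is within total variation distance $e^{-n^2}$ of the ideal vector with coordinates rounded to multiples of $n^{-3}$. The tables are sampled in this way and stored. The bits for $W_\mu$ are the value at $\mu$ of a stored random polynomial of degree at most $n$ over a sufficiently large binary field. This gives the \emph{stored word} $\hat x_\mu$, computable from $\mu$ in polynomial time.

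Couple each sampled vector with an ideal one, using fresh randomness for each. The ideal vectors then have the laws and the independence stated in (ii) and (iv). Outside an event of probability $e^{-n^2+O(n)}$, all sampled vectors are roundings of the ideal ones. This probability is negligible in every estimate below, and we ignore the event. Thus
\begin{equation}\label{eq:round}
\|\hat x_\mu-x_\mu\|\le n^{-2}\quad\text{for all }\mu,
\end{equation}
and the sampled vectors satisfy the norm conditions in (ii) and (iv) with $\eta$ in place of $\eta/2$.

\subsection{An example: the kissing angle}

For $\theta=60^\circ$, Theorem~\ref{thm:main} gives kissing configurations with at least $c\,n^{3/2}(2/\sqrt3)^n$ points, for some $c>0$, that are decodable up to $30^\circ$. Theorem~\ref{thm:enc} allows any list radius below $\arcsin(e^{-1/2})\approx37.3^\circ$. Before step (iii) the concatenated code has rate close to $f(1)=-\ln\sin\phi-\frac12\cos^2\phi$. Table~\ref{tab} compares this rate with Shannon's at several angles.

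\begin{table}[htb]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$\theta$ & Shannon rate & rate before selection, $\phi=\theta/2$ & list radius $\arcsin(d/\sqrt e)$\\
\hline\hline
$10^\circ$ & 2.526 & 2.804 & $6.1^\circ$\\ \hline
$30^\circ$ & 1.000 & 1.277 & $18.3^\circ$\\ \hline
$60^\circ$ & 0.208 & 0.459 & $37.3^\circ$\\ \hline
$80^\circ$ & 0.022 & 0.214 & $51.2^\circ$\\ \hline
\end{tabular}
\caption{Rates in bits per dimension and the limiting list radius.}
\label{tab}
\end{table}

\section{The Distance Distribution}
\label{sec:dist}

The words of $\mathcal C_k$ that vanish on $z$ given blocks form a fraction $Q^{-\min(z,k)}$ of that code. We first estimate the corresponding fraction for $\mathcal C$.

\begin{prop}\label{p:outer}
If $0\le z\le N$ and $\zeta=z/N$, then
\[
Q^{-\sum_{j=1}^J\min(z,k_j)}\le\exp\big(-NB(f(\zeta)-6\eta\zeta)\big).
\]
\end{prop}
\begin{IEEEproof}
The sum equals $N\int_0^\zeta\#\{j\ge1:k_j>wN\}\,dw$. We have $k_j>wN$ whenever $ae^{2(j+4)\eta}\le1-w-1/N$. For $w\le1-a$ and large $n$ this gives
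\[
\eta\,\#\{j\ge1:k_j>wN\}\ge\tfrac12\ln\frac{1-w-1/N}{a}-5\eta\ge f'(w)-6\eta .
\]
For $w>1-a$ we have $f'(w)=0$, and the same bound is trivial.
\end{IEEEproof}

Take $z=N$ and require $6\varepsilon\le\gamma\rho/2$. Proposition~\ref{p:exp} gives $\ln|\mathcal C|\ge NB(I(\rho)+\gamma\rho/2)$. By \eqref{eq:cap}, $|\mathcal C|\ge n/s_n(\theta)\ge M$ for large $n$, as step (iii) requires.

\begin{prop}\label{p:pair}
Let $\mu\ne\nu$, and let $\mathcal Z$ be the event that $T(\mu)$ and $T(\nu)$ have the same address in some coded block.
\begin{itemize}
\item[(a)] Conditionally on the complement of $\mathcal Z$, the law of $(x_\mu,x_\nu)$ is at most $1+o(1)$ times the law of two independent uniform points of $S^{n-1}$.
\item[(b)] For $\theta\le\alpha\le\pi/2$ we have $\Pr[\mathcal Z\text{ and }\angle(x_\mu,x_\nu)\le\alpha]\le n^{-2}s_n(\alpha)$.
\end{itemize}
\end{prop}
\begin{IEEEproof}
A standard Gaussian vector in $\R^n$ violates one of the norm conditions in (ii) and (iv) with probability at most $2Ne^{-c\eta^2B}$, where $c>0$ is absolute. Since $\eta^2B\ge\frac12\varepsilon m\ln n$, this is $o(1)$ when $m$ is large. Off $\mathcal Z$, the two vectors \eqref{eq:word} are independent standard Gaussian vectors, each conditioned on an event of probability $1-o(1)$. This proves (a).

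For (b), put $\tau=\cos\alpha\in[0,\rho]$. Fix a nonempty set $Z$ of coded blocks, and let $z=|Z|$ and $\zeta=z/N<1$. The difference $T(\mu)-T(\nu)$ is uniform among the nonzero elements of $\mathcal C$. The probability that it vanishes on $Z$ is therefore at most the bound in Proposition~\ref{p:outer}.

Condition on $T$, and suppose that the addresses agree in exactly the coded blocks of $Z$. The two vectors \eqref{eq:word} have the form $(w,u)$ and $(w,u')$, where $u$ and $u'$ are independent and have dimension $n'\ge n-z(B+1)$. Each of $u,u'$ is a standard Gaussian vector conditioned on an event of probability at least $1/2$. By Proposition~\ref{p:common} and the norm conditions, $\angle(x_\mu,x_\nu)\le\alpha$ implies
\[
\cos\angle(u,u')\ge t:=\tau-(1-\tau)e^{2\eta}\frac{\zeta}{1-\zeta}.
\]
By \eqref{eq:cap}, this has probability at most $4e^{-(n'-1)I(t)}$.

In the rest of the proof $C$ denotes constants that depend only on $\theta$. The function $I$ is bounded and Lipschitz on $(-\infty,\rho]$, so
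\[
(1-\zeta)I(t)\ge h_\tau(\zeta)-C\eta\zeta,\qquad |I(t)-I(\tau)|\le C\zeta .
\]
Write $n-1=NB+b$, where $-1\le b<B$. Then $n'-1\ge(N-z)B+b-z$. Using $B\zeta\le z\le\eta zB$, we get
\[
(n'-1)I(t)\ge NB\,h_\tau(\zeta)+bI(\tau)-C\eta zB .
\]
Multiply the two probability bounds, and apply Proposition~\ref{p:exp} with $\min(\zeta,\rho)\ge\rho\zeta$. The contribution of $Z$ is at most
\[
4\exp\big(-(n-1)I(\tau)-(\gamma\rho-C\eta)zB\big).
\]
Choose $\varepsilon$ so that $C\varepsilon\le\gamma\rho/2$, and $m$ so that $e^{-\gamma\rho B/2}\le n^{-5}$. The sum over all nonempty $Z$ is then at most $4\big((1+n^{-5})^N-1\big)\sin^{n-1}\alpha$. By \eqref{eq:cap} this is less than $n^{-2}s_n(\alpha)$ for large $n$.
\end{IEEEproof}

In particular,
\begin{equation}\label{eq:pair}
\Pr[\angle(x_\mu,x_\nu)\le\alpha]\le(1+o(1))s_n(\alpha),\qquad\theta\le\alpha\le\pi/2 .
\end{equation}
By \eqref{eq:cap2}, changing $\alpha$ by $O(n^{-2})$ changes $s_n(\alpha)$ by a factor $1+o(1)$. So \eqref{eq:round} and \eqref{eq:pair} prove Theorem~\ref{thm:enc}(b).

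\section{Density Beyond the Shannon Bound}
\label{sec:dens}

Suppose that $M$ is a small multiple of $n/s_n(\theta)$. A word then has up to order $n$ neighbors at angle below $\theta$, and discarding every word that has such a neighbor is no longer an option. However, the caps of radius $\theta/2$ typically overlap only to a depth of order $1/n$. We show that most Voronoi cells still contain a cap of radius $\theta/2$, with a slightly different center. These caps are disjoint, and a nearest-word decoder for the original words also decodes the new centers.

\subsection{A system of inequalities}

Finding the new center is a feasibility problem like that of the spherical perceptron \cite{Gardner}. We solve it by an exchange argument familiar from linear programming \cite{Clarkson}. Call a family of vectors \emph{well conditioned} if
\[
\tfrac14\sum_\nu t_\nu^2\le\Big\|\sum_\nu t_\nu e_\nu\Big\|^2\le4\sum_\nu t_\nu^2
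\]
for all real coefficients $t_\nu$, where the $e_\nu$ are the vectors of the family.

\begin{prop}\label{p:lp}
Let $(e_\nu)$ be finitely many unit vectors in a Euclidean space, and let $(b_\nu)$ be real numbers. Put
\[
w_\nu=1+(b_\nu^+)^2,\qquad V=\#\{\nu:b_\nu\le1\}+\sum_\nu(b_\nu^-)^2 .
\]
Let $L\ge37V+1$, and call a set $S$ of indices \emph{light} if $\sum_{\nu\in S}w_\nu\le L$. If $(e_\nu)_{\nu\in S}$ is well conditioned for every light $S$, then there is a vector $\xi$ with $\|\xi\|^2\le4V$ and $\langle\xi,e_\nu\rangle\le b_\nu$ for all $\nu$.
\end{prop}
\begin{IEEEproof}
For light $S$, the equations $\langle\xi,e_\nu\rangle=-b_\nu^-$, $\nu\in S$, have a solution of squared norm at most $4V$. Hence the inequalities indexed by $S$ have a unique solution $\xi_S$ of least norm, and $\|\xi_S\|^2\le4V$.

Choose a light $S$ that maximizes $\|\xi_S\|$. By convexity, deleting the inequalities that are strict at $\xi_S$ does not change $\xi_S$. We may therefore assume that all of them are equalities. Then
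\[
\sum_{\nu\in S}b_\nu^2=\sum_{\nu\in S}\langle\xi_S,e_\nu\rangle^2\le4\|\xi_S\|^2\le16V .
\]
At most $V$ indices of $S$ have $b_\nu\le1$, and at most $16V$ have $b_\nu>1$. So $\sum_{\nu\in S}w_\nu\le33V$.

Suppose that $\xi_S$ violates the inequality of some index $\nu$. Then $b_\nu<\|\xi_S\|$, so $w_\nu\le1+4V$ and $S\cup\{\nu\}$ is light. By uniqueness of the least-norm solution, $\|\xi_{S\cup\{\nu\}}\|>\|\xi_S\|$. This contradicts the choice of $S$.
\end{IEEEproof}

\subsection{Caps inside the Voronoi cells}

Given $\theta$, choose $\theta_0<\theta$ and $\theta/2<\phi<\pi/2$ with $\sin\phi<d_0/\sqrt e$, where $d_0=2\sin(\theta_0/2)$. This is possible because $e<4$. Apply the construction with the angles $\theta_0$ and $\phi$, and with
\[
M\le\sigma n/s_n(\theta),\qquad0<\sigma\le1 .
\]
Proposition~\ref{p:pair} and \eqref{eq:pair} now hold for all $\alpha\in[\theta_0,\pi/2]$. We keep the notation $d=2\sin(\theta/2)$. Constants in this subsection may depend on the parameters of the construction, but not on $\sigma$ or $n$.

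\begin{prop}\label{p:move}
For each label $\mu$, with probability at least $1-C\sigma-o(1)$ there is a point $p_\mu\in S^{n-1}$ within angle $n^{-1/2}$ of $x_\mu$ such that
\begin{equation}\label{eq:margin}
\langle y,x_\mu-x_\nu\rangle\ge\frac{d_0}{2n}
\end{equation}
for all $\nu\ne\mu$ and all unit vectors $y$ with $\angle(y,p_\mu)\le\theta/2$.
\end{prop}
\begin{IEEEproof}
Let $H$ be the space of vectors that are supported on the free part and orthogonal to $W_\mu$. Then $H\perp x_\mu$, and $\dim H\ge\kappa n$ with $\kappa=a\varepsilon/4$. For $\nu\ne\mu$, write the projection of $x_\nu$ on $H$ as $\beta_\nu e_\nu$, where $e_\nu$ is a unit vector and $0\le\beta_\nu\le1$. Put
\[
D_\nu=\|x_\mu-x_\nu\|,\qquad g_\nu=n(D_\nu-d)-4,\qquad
\beta=\min\Big(\frac d2,\ \frac{\sqrt\kappa\,\sin\theta_0}{2}\Big).
\]
Let $b_\nu=\beta g_\nu$ if $g_\nu\ge0$, and $b_\nu=g_\nu/\beta$ if $g_\nu<0$. Define $w_\nu$ and $V$ as in Proposition~\ref{p:lp}, and let $U=\sum_\nu e^{-w_\nu}$.

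\emph{Step 1: exceptional neighbors.} Let $\mathcal A$ be the event that $D_\nu\ge d_0$ for all $\nu$, and that $\beta_\nu\ge\beta$ whenever $g_\nu<0$. We claim that $\Pr[\mathcal A]=1-o(1)$.

The first condition fails with probability at most $(1+o(1))Ms_n(\theta_0)=e^{-\Omega(n)}$. For the second, $g_\nu<0$ means that the angle $\alpha$ between $x_\mu$ and $x_\nu$ is at most $\theta+O(1/n)$. A cap of that radius has measure $O(s_n(\theta))$. By Proposition~\ref{p:pair}(b), the labels for which $\mathcal Z$ occurs contribute $O(Mn^{-2}s_n(\theta))=o(1)$.

For the other labels, Proposition~\ref{p:pair}(a) lets us compute with independent uniform points. In that model $x_\nu=x_\mu\cos\alpha+u\sin\alpha$, where $u$ is uniform on the unit sphere of $x_\mu^\perp$ and independent of $\alpha$. The projection of $u$ on $H$ has norm at least $\sqrt\kappa/2$, except with probability $e^{-\Omega(n)}$. So the labels with $\alpha\ge\theta_0$, $g_\nu<0$ and $\beta_\nu<\beta$ contribute $O(Ms_n(\theta))e^{-\Omega(n)}=o(1)$. This proves the claim.

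\emph{Step 2: the number of neighbors.} By \eqref{eq:pair} and \eqref{eq:cap2}, for all $t\ge0$,
\[
\E\,\#\{\nu:g_\nu\le t\}\le C\sigma n\,e^{Ct},\qquad
\E\,\#\{\nu:g_\nu\le-t,\ D_\nu\ge d_0\}\le C\sigma n\,e^{-t/C}.
\]
Here \eqref{eq:cap2} is used for angles in $[\theta_0,\theta/2+\pi/4]$. Larger angles correspond to $t=\Omega(n)$, where the first bound follows from the trivial bound $M$. Summing over integer values of $t$ gives
\begin{equation}\label{eq:UV}
\E\,U\le C\sigma n,\qquad\E\,[V\,\mathbf 1_{\mathcal A}]\le C\sigma n .
\end{equation}

\emph{Step 3: light sets.} We use a standard consequence of Gaussian concentration \cite[Ch.~3--4]{Vershynin}. There is $c_1\in(0,1)$, depending only on $\kappa$, such that at most $c_1n$ independent uniform unit vectors in dimension at least $\kappa n$ are well conditioned with probability at least $1-e^{-c_1n}$. Put $L=c_1n/3$. Every light set has at most $L$ elements.

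Let $\mathcal X$ consist of $T$, the tables and $W_\mu$, and put $\bar U=\E[U\mid\mathcal X]$. Given $\mathcal X$, the number $w_\nu$ depends only on $\|W_\nu\|$ and $\langle W_\nu,W_\mu\rangle$. The law of $W_\nu$ is invariant under rotations, so $e_\nu$ is uniform on the unit sphere of $H$ and independent of $w_\nu$. By (iv), any $n$ of the pairs $(w_\nu,e_\nu)$ are independent given $\mathcal X$. Therefore, given $\mathcal X$, the probability that some light set is not well conditioned is at most
\[
e^{-c_1n}\sum_{|S|\le L}\Pr\Big[\sum_{\nu\in S}w_\nu\le L\ \Big|\ \mathcal X\Big]
\le e^{L-c_1n}\sum_{S}\prod_{\nu\in S}\E[e^{-w_\nu}\mid\mathcal X]
\le e^{L+\bar U-c_1n}.
\]
This is at most $e^{-L}$ when $\bar U\le L$. Apply Markov's inequality to \eqref{eq:UV}. With probability at least $1-C\sigma-o(1)$, the event $\mathcal A$ holds, $V\le L/40$, and every light set is well conditioned.

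\emph{Step 4: the new center.} In that case Proposition~\ref{p:lp} gives $\xi\in H$ with $\|\xi\|^2\le n$ and $\langle\xi,e_\nu\rangle\le b_\nu$ for all $\nu$. We claim that
\[
\langle\xi,x_\nu\rangle\le\beta_\nu b_\nu\le D_\nu g_\nu/2 .
\]
If $g_\nu\ge0$, this follows from $\beta_\nu\beta\le d/2\le D_\nu/2$. If $g_\nu<0$, it follows from $\beta_\nu/\beta\ge1\ge D_\nu/2$.

Let $r_\nu=(x_\mu-x_\nu)/D_\nu$ be the unit normal of the hyperplane bisecting $x_\mu$ and $x_\nu$. Since $\xi\perp x_\mu$,
\[
\langle x_\mu+\xi/n,\ r_\nu\rangle=\frac{D_\nu}2-\frac{\langle\xi,x_\nu\rangle}{nD_\nu}\ge\frac{D_\nu}2-\frac{g_\nu}{2n}=\frac d2+\frac2n .
\]
Let $p_\mu$ be the normalization of $x_\mu+\xi/n$, a vector of norm at most $1+1/(2n)$. Then $\angle(p_\mu,x_\mu)\le n^{-1/2}$ and $\langle p_\mu,r_\nu\rangle\ge\sin(\theta/2)+1/n$. So $p_\mu$ is at angular distance at least $\theta/2+1/n$ from the bisecting hyperplane, on the side of $x_\mu$. Every unit vector $y$ within $\theta/2$ of $p_\mu$ thus satisfies $\langle y,r_\nu\rangle\ge\sin(1/n)$. Since $D_\nu\ge d_0$, this gives \eqref{eq:margin}.
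\end{IEEEproof}

\section{Decoding}
\label{sec:dec}

We return to the construction with general $\theta$ and $\phi$. The decoder recovers the layers in the order $J,J-1,\dots,1$. Once the layers above $j$ are known, each block is confined to $Q^j$ entries of its table. We call such a set of entries a \emph{subtable of level $j$}. Define $\psi_j\in(0,\pi/2)$ by $\sin\psi_j=e^{-(j+2)\eta}$.

\begin{prop}\label{p:inner}
There is $\ell$, depending only on $a$ and $\varepsilon$, such that the following holds with probability $1-o(1)$. For every coded block, every $j\le J$ and every $y$, at most $\ell$ stored entries of any subtable of level $j$ are within angle $\psi_j$ of $y$.
\end{prop}
\begin{IEEEproof}
Define $\psi_j'\in(0,\pi/2)$ by $\sin\psi_j'=e^{-(j+3/2)\eta}$. By \eqref{eq:J}, $\psi_j'-\psi_j\ge2\delta$ with $\delta=\varepsilon\sqrt a/8$. The unit sphere of a block has a $\delta$-net of at most $A^B$ points, where $A$ depends only on $\delta$. If $\ell$ stored entries lie within $\psi_j$ of $y$, then the corresponding ideal entries lie within $\psi_j'$ of a point of the net.

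The ideal entries have independent uniform directions. By \eqref{eq:cap}, for a fixed subtable and a fixed point of the net this event has probability at most
\[
\big(Q^j\sin^{B-1}\psi_j'\big)^\ell\le\big(a^{-1/2}Q^{-3/2}\big)^\ell\le Q^{-\ell}.
\]
There are at most $NJQ^JA^B$ choices of subtable and net point. Since $N\le Q$ and $A^B\le Q^{2\ln A/\varepsilon}$, and by \eqref{eq:J}, this number is at most a power of $Q$ whose exponent depends only on $a$ and $\varepsilon$. Take $\ell$ larger than that exponent.
\end{IEEEproof}

For the outer codes we use the linear-algebraic list recovery of folded Reed--Solomon codes, due to Vadhan and to Guruswami and Wang \cite{GW}. We include the short proof in the form needed here.

\begin{prop}\label{p:frs}
Let $0<\lambda<1$, $s=\lceil3\ell/\lambda\rceil$, $m\ge3s/\lambda$ and $N\ge3/\lambda$. Let $S_1,\dots,S_N\subset\Sigma$ have at most $\ell$ elements each. At most $q^s$ words of $\mathcal C_k$ have their $i$th symbol in $S_i$ for at least $k+\lambda N$ values of $i$, and they can be found in time polynomial in $q^s$.
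\end{prop}
\begin{IEEEproof}
We may assume that $k+\lambda N\le N$. Put $D=\lceil\ell Nm/s\rceil\le2\lambda Nm/3$. Find polynomials $A_0,\dots,A_s$, not all zero, with $\deg A_0<D+km$ and $\deg A_r\le D$ for $r\ge1$, such that
\[
A_0(X)+\sum_{r=1}^sA_r(X)\,u_{t+r}=0\quad\text{at }X=\omega^{(i-1)m+t}
\]
for all $i$, all $(u_1,\dots,u_m)\in S_i$ and all $0\le t\le m-s$. This is possible because there are more than $\ell Nm$ unknowns and at most $\ell Nm$ linear conditions.

If the word of a polynomial $p$ has the stated agreement, then $A_0(X)+\sum_rA_r(X)p(\omega^{r-1}X)$ has at least $(k+\lambda N)(m-s)\ge km+D$ zeros. It therefore vanishes identically.

Cancel the largest power of $X$ that divides all the $A_r$. If now $A_1(0)=\dots=A_s(0)=0$, then $A_0(0)\ne0$ and there is no solution $p$. Otherwise the coefficient of $X^t$ in the identity determines the $t$th coefficient of $p$ from the earlier ones, unless $\sum_{r\ge1}A_r(0)\omega^{t(r-1)}=0$. That happens for fewer than $s$ values of $t<km$. So the solutions form an affine space of dimension less than $s$, which we enumerate.
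\end{IEEEproof}

\subsection{The decoding algorithm}

Take $\lambda=a\varepsilon/2$, and let $m$ be large enough for Proposition~\ref{p:frs}. Given $y$, start with one empty candidate. For $j=J,\dots,1$, and for each candidate for the layers above $j$, do the following.
\begin{itemize}
\item[(i)] In each coded block $i$, scan the subtable of level $j$ selected by the candidate. Let $S_i$ be the set of layer-$j$ symbols of the entries within angle $\psi_j$ of $y_i$. Put $S_i=\emptyset$ for the blocks of the free part, and also if this set has more than $\ell$ elements.
\item[(ii)] Extend the candidate by each word of $\mathcal C_{k_j}$ returned by Proposition~\ref{p:frs}.
\end{itemize}
This produces at most $q^{sJ}=n^{O(1)}$ elements of $\mathcal C$. Apply $T^{-1}$ to each of them, and output those labels $\mu<M$ for which $\angle(y,\hat x_\mu)\le\phi$. All comparisons of angles can be made exactly, since $e^{\eta}=q^{m/B}$. The running time is polynomial.

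\begin{IEEEproof}[Proof of Theorem~\ref{thm:enc}]
Part (b) was proved in Section~\ref{sec:dist}. For (a), assume the conclusion of Proposition~\ref{p:inner}, and let $\angle(y,\hat x_\mu)\le\phi$. Before normalization the stored word has squared norm at most $e^\eta NB$, and each of its coded blocks has squared norm at least $e^{-\eta}B$. By Proposition~\ref{p:blocks}, at most $Nae^{(2j+6)\eta}$ coded blocks make an angle greater than $\psi_j$ with the corresponding block of $y$.

Suppose that the layers of $T(\mu)$ above $j$ form one of the candidates. For that candidate, the number of blocks whose set $S_i$ contains the correct symbol is at least
\[
N-N_0-Nae^{(2j+6)\eta}\ge k_j+2a\eta N-N_0\ge k_j+\lambda N .
\]
So layer $j$ of $T(\mu)$ is found. By induction on the layers, $\mu$ is in the output.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Use the parameters of Section~\ref{sec:dens}-B, with $M$ between $\sigma n/(2s_n(\theta))$ and $\sigma n/s_n(\theta)$. Let $\mathcal D$ run the list decoder and return the label of the nearest stored word in the list. Let $G$ be the set of labels for which the conclusion of Proposition~\ref{p:move} holds. By Markov's inequality, $|G|\ge M/2$ with probability at least $1-2C\sigma-o(1)$. Fix $\sigma$ so small that, with probability at least $0.99$ for large $n$, this holds and the list decoder is correct.

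By \eqref{eq:margin}, the closed caps of radius $\theta/2$ about the points $p_\mu$ lie in the interiors of distinct Voronoi cells of the ideal words. They are therefore disjoint, which proves (a) with $c_\theta=\sigma/4$. Part (c) follows from \eqref{eq:round}.

For (b), let $\mu\in G$ and $\angle(y,p_\mu)\le\theta/2$. Then $\angle(y,\hat x_\mu)\le\theta/2+2n^{-1/2}\le\phi$, so $\mu$ is in the list. By \eqref{eq:margin} and \eqref{eq:round}, $\hat x_\mu$ is strictly nearer to $y$ than every other stored word. Hence $\mathcal D(y)=\mu$.
\end{IEEEproof}

\subsection{Consequences for communication}

An encoder with private randomness can serve every message, although it cannot recognize the discarded labels. The noise in the next statement may depend on the transmitted word.

\begin{cor}\label{c:all}
Let $0<R<-\ln\sin\theta$. In randomized polynomial time one can construct a randomized encoder for at least $e^{nR}$ messages and a deterministic decoder, both running in polynomial time, which have the following property with probability $1-o(1)$. For every message, except with probability $e^{-\Omega(n)}$ over the coins of the encoder, all vectors within angle $\theta/2$ of the transmitted word are decoded correctly.
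\end{cor}
\begin{IEEEproof}
Let $\delta=\frac13\min(R,I(\rho)-R)$ and $K=\lceil e^{\delta n}\rceil$. Let $M'$ be the least power of two that is at least $e^{nR}$. Apply Theorem~\ref{thm:enc} with $M=KM'$, and view the labels as pairs in $\F_{M'}\times\Omega$, where $\Omega\subset\F_{M'}$ has $K$ elements. We have $Ms_n(\theta)=O(e^{-2\delta n})$. So with probability $1-o(1)$ at most a fraction $\zeta=e^{-\delta n}$ of the labels are not isolated.

Publish a random polynomial $g$ over $\F_{M'}$ of degree less than $t=2\log_2M'$. To send $u\in\F_{M'}$, choose $k\in\Omega$ at random and use the label $(u+g(k),k)$. The label determines $u$.

For fixed $u$, let $X$ be the number of $k$ whose label is not isolated. As a function of $g$, this is a sum of $t$-wise independent indicators with total mean at most $\zeta K$. Hence $\E[X(X-1)\cdots(X-t+1)]\le(\zeta K)^t$, and $\Pr[X\ge2\zeta K+t]\le2^{-t}$. By a union bound, with probability at least $1-1/M'$ every message has $X/K\le2\zeta+t/K=e^{-\Omega(n)}$.
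\end{IEEEproof}

Finally, consider the Gaussian channel $y=\sqrt{nP}\,\hat x_\mu+z$, where $z$ is standard Gaussian. The best known lower bound on its reliability function at low rates is Shannon's expurgated exponent \cite{Shannon},
\[
E_x(R)=\frac P4\Big(1-\sqrt{1-e^{-2R}}\Big).
\]
The classical polynomial-time decoders for concatenated codes guarantee smaller exponents at positive rates \cite{Forney,BZ}. The next result covers, for large $P$, all rates up to about $2.75$ bits below capacity.

\begin{cor}\label{c:gauss}
Let $R=-\ln\sin\theta\le\frac12\ln(P/45)$, and take $M=\lfloor1/(ns_n(\theta))\rfloor=e^{nR-o(n)}$ and $\sin^2\phi=d^2/3$ in Theorem~\ref{thm:enc}. With probability $1-o(1)$, for all but a vanishing fraction of the labels, the polynomial-time decoder that returns the nearest word in the list errs with probability at most $e^{-nE_x(R)+o(n)}$.
\end{cor}
\begin{IEEEproof}
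Note that $E_x(R)=P(1-\rho)/4=Pd^2/8$. The transmitted word is missing from the list only if $\|z\|^2\ge un$, where $u=Pd^2/3$. Since $d^2\ge\sin^2\theta=e^{-2R}$, we have $u\ge15$. The Chernoff bound for this event is
\[
e^{-n(u-1-\ln u)/2}\le e^{-3nu/8}=e^{-nE_x(R)} .
\]

All but an expected fraction $O(1/n)$ of the labels are isolated. For an isolated label $\mu$, the probability that another word is at least as near to $y$ is at most
\[
Y_\mu=\sum_{\nu:\ \tau_\nu<\rho}e^{-nP(1-\tau_\nu)/4},\qquad\tau_\nu=\langle\hat x_\mu,\hat x_\nu\rangle .
\]
On $[0,\rho]$ we have $I'\le e^{2R}\le P/45$. Thus $R=I(\rho)\le\rho P/45$, and $I(\tau)+P(1-\tau)/4$ is decreasing on this interval. Also $M=O(e^{nR})$ by \eqref{eq:cap}.

The terms with $\tau_\nu\le\rho/2$ contribute at most $Me^{-nP(1-\rho/2)/4}=O(e^{-nE_x(R)})$. Divide $[\rho/2,\rho]$ into $n$ equal intervals. By Theorem~\ref{thm:enc}(b) and \eqref{eq:cap}, the interval with left endpoint $\tau$ contributes to $\E Y_\mu$ at most
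\[
O\big(e^{n(R-I(\tau)-P(1-\tau)/4)}\big)=O(e^{-nE_x(R)}).
\]
By Markov's inequality, all but an expected fraction $O(1/n)$ of the labels have $Y_\mu\le n^2e^{-nE_x(R)}$. Replacing $y$ by a rational vector at distance at most one multiplies these error bounds by at most $e^{O(\sqrt n)}$.
\end{IEEEproof}

\section{Conclusion}

At every acute angle, spherical codes can exceed the Chabauty--Shannon--Wyner bound by a factor linear in the dimension and still be decoded in polynomial time up to half the prescribed minimum angle. The proof rests on two facts. Layered concatenation reaches any list radius below $\arcsin(d/\sqrt e)$, and hence beyond the packing radius, while its pairwise angles remain as favorable as those of a random code. The words can then be moved inside their Voronoi cells at no cost to the decoder.

Three questions are left open. The first is whether the remaining factor $\log n$ of \cite{CJMS} is compatible with efficient decoding. The second is whether the Shannon rate can be reached by a polynomial-time encoder with no discarded labels. The third is whether it can be reached by a deterministic polynomial-time construction, which is the problem posed in \cite{LS,SB}.

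\end{document}
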